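\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}
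\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Eu}{Eu}

\title[Ext Vanishing and Multiplicity One]{Ext Vanishing and Multiplicity One for Strongly Tempered Pairs in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H\subseteq G$ be connected reductive groups over a non-archimedean local field of any characteristic. Assume that the pair is strongly tempered, so that tempered matrix coefficients of $G$ are integrable over $H$. We prove that $\Ext^i_H(I,\chi)=0$ for every standard module $I$ of $G$, every character $\chi$ of $H$ and every $i>0$, and that $\dim\Hom_H(I,\chi)$ is independent of the continuous parameter of $I$. We deduce that the pair has multiplicity one as soon as an anti-involution preserves \emph{almost every} double coset of $H$.

The vanishing theorem applies to the restriction of standard modules to essentially any reductive subgroup. It includes the vanishing predicted by Prasad for the corank one Gan--Gross--Prasad pairs. For these pairs we also obtain the multiplicity one theorems of \cite{AGRS}, \cite{Wa12} and \cite{Mez} for connected groups, extended to standard modules, with no analysis of singular distributions. The proofs use Morse theory for Busemann functions on the Bruhat--Tits building.
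\end{abstract}
\maketitle

\section{Introduction}

Let $\FF$ be a non-archimedean local field of arbitrary characteristic. Let $G$ be a connected reductive group over $\FF$ and $H\subseteq G$ a connected reductive $\FF$-subgroup, with Lie algebras $\fg,\fh$. We use the same letters for the groups of $\FF$-points. Let $S$ be a maximal split torus of $H$. If $\mathfrak l$ is a representation of $S$ with weight spaces $\mathfrak l_\alpha$, put
$$\rho_{\mathfrak l}(\gamma):=\frac12\sum_\alpha \dim \mathfrak l_\alpha\cdot|\alpha(\gamma)|,\qquad \gamma\in X_*(S)\otimes\RR .$$
The pair $(G,H)$ is called \emph{strongly tempered} if
\begin{equation}\label{ST}
2\rho_\fh(\gamma)<\rho_\fg(\gamma)\quad\text{for all }\gamma\neq0 .
\end{equation}
This inequality makes the tempered matrix coefficients of $G$ integrable over $H$ (Lemma \ref{integrable}). We do not assume that $H$ is spherical.

Let $P=MN$ be a parabolic subgroup of $G$, let $\omega$ be an irreducible tempered representation of $M$, and let $\lambda\in\fa_{M,\CC}^*$ define an unramified character of $M$. Write $I_P(\omega,\lambda)$ for the normalized induction of the twist of $\omega$ by $\lambda$. We call it a \emph{standard module} if $\re\lambda$ lies in the closed positive chamber of $P$. Every irreducible smooth representation is a quotient of a standard module.

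Our first two main theorems describe the restriction of standard modules to $H$.

\begin{theorem}\label{Ext vanishing}
Let $(G,H)$ be strongly tempered. For every standard module $I$ of $G$ and every smooth character $\chi$ of $H$,
$$\Ext^i_H(I,\chi)=0\quad\text{for all } i>0.$$
\end{theorem}

\begin{theorem}\label{constancy}
Let $(G,H)$ be strongly tempered, and fix $P$ and $\omega$. Then
$$\dim\Hom_H(I_P(\omega,\lambda),\chi)\in\{0,1,2,\dots,\infty\}$$
is the same for all $\lambda$ for which $I_P(\omega,\lambda)$ is standard. It is also unchanged when $\chi$ is multiplied by an unramified character of $H$.
\end{theorem}

The criterion of Gelfand and Kazhdan \cite{GK} derives multiplicity one from the invariance of \emph{all} bi-$H$-invariant distributions under an anti-involution. In applications the generic double cosets are easy to handle, and nearly all the work goes into the singular ones. Our third main theorem says that for strongly tempered pairs the singular double cosets can be ignored.

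\begin{theorem}\label{generic trick}
Let $(G,H)$ be strongly tempered. Let $\vartheta$ be a continuous anti-involution of $G$ with $\vartheta(H)=H$, such that $\vartheta(g)\in HgH$ for almost every $g\in G$. Then
$$\dim\Hom_H(\pi,\CC)\leq1$$
for every standard module $\pi$ of $G$, and hence for every irreducible smooth representation $\pi$ of $G$.
\end{theorem}

Sections \ref{reformulations}--\ref{convergence} prove Theorems \ref{Ext vanishing} and \ref{constancy} together. Theorem \ref{generic trick} is proved in Section \ref{tempered}.

\begin{remark}
The positivity of $\re\lambda$ is needed. Let $H$ be the diagonal torus of $G=PGL_2(\FF)$ and let $I=C^\infty(\mathbb P^1(\FF))$, a principal series with negative parameter. Evaluation at $0$ and at $\infty$ gives two invariant functionals, although the generic multiplicity is one. The constant function gives $\Ext^1_H(I,\CC)\neq0$.
\end{remark}

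\subsection{Corollaries of the main theorems}
The following statements are deduced in Section \ref{corollaries}. The first says that non-tempered representations never have larger multiplicities than tempered ones.

\begin{corollary}\label{bound}
Let $(G,H)$ be strongly tempered and let $\chi$ be a unitary character of $H$. For every irreducible smooth representation $\pi$ of $G$ there is an irreducible tempered representation $\pi'$ with
$$\dim\Hom_H(\pi,\chi)\leq\dim\Hom_H(\pi',\chi).$$
\end{corollary}

The second concerns general branching problems, and the pair $(G,H)$ in it need not be strongly tempered. We write $J^\vee$ for the contragredient of $J$.

\begin{corollary}\label{branching}
Let $H\subseteq G$ be connected reductive groups such that no non-trivial split torus of $H$ acts trivially on $\fg/\fh$. Let $I$ and $J$ be standard modules of $G$ and $H$. Then
$$\Ext^i_H(I,J^\vee)=0\quad\text{for all }i>0,$$
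and $\dim\Hom_H(I,J^\vee)$ is independent of the continuous parameters of $I$ and $J$.
\end{corollary}

For the third, let $\KK$ be either $\FF$ or a quadratic \'etale $\FF$-algebra. If $\KK=\FF$, assume that $\operatorname{char}\FF\neq2$. Let $W=V\oplus\KK e$ be an orthogonal decomposition of a non-degenerate symmetric space (if $\KK=\FF$) or Hermitian space (otherwise). Let $G(V)\subseteq G(W)$ be the special orthogonal or unitary groups. The case $\KK=\FF\times\FF$ gives $GL_n\subseteq GL_{n+1}$.

\begin{corollary}\label{GGP}
Let $I$ and $J$ be standard modules of $G(W)$ and $G(V)$. Then
$$\dim\Hom_{G(V)}(I,J^\vee)\leq1,\qquad \Ext^i_{G(V)}(I,J^\vee)=0\quad\text{for all } i>0,$$
and the first dimension is independent of the continuous parameters of $I$ and $J$. In particular, $\dim\Hom_{G(V)}(\pi,\pi')\leq1$ for all irreducible $\pi$ and $\pi'$.
\end{corollary}

In characteristic $0$ the members of generic $L$-packets of these groups are standard modules (\cite{MW}, \cite{GI}), so the vanishing applies to them.

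\subsection{Comparison with previous works}
The last assertion of Corollary \ref{GGP} was proved in characteristic $0$ in \cite{AGRS} and \cite{Wa12}. It was carried over to all characteristics for $GL_n$ in \cite{AAG}, and to odd characteristic for the other groups in \cite{Mez}, which is the starting point of this paper. These proofs rest on a study of invariant distributions on singular sets, tailored to the pair at hand. As explained in \cite{Mez}, inseparable extensions obstruct part of that study in positive characteristic. Further strongly tempered models have recently been treated one at a time, again through distributions, by Ge (\cite{Ge1}, \cite{Ge2}). Theorem \ref{generic trick} and Corollary \ref{bound} replace this analysis by a general principle when $H$ is reductive.

The vanishing of higher Ext groups in the Gan--Gross--Prasad setting was conjectured by Prasad \cite{Pra}. For $GL_n$ it was proved for generic representations by Chan and Savin \cite{CS} and for standard modules by Chan \cite{Cha}. For tempered representations of $p$-adic classical groups it was proved by R.~Chen \cite{Che}. The passage from tempered to standard multiplicities for $p$-adic special orthogonal groups is due to M{\oe}glin and Waldspurger \cite{MW}, and it was adapted to unitary groups in \cite{GI}. The arguments for non-tempered representations in these works use Mackey theory specific to the classical towers. We know of no earlier form of Theorems \ref{Ext vanishing}--\ref{generic trick} for general pairs, even in characteristic $0$. We treat only reductive $H$ and non-archimedean $\FF$, so models involving a unipotent character or a Weil representation are outside the scope of this paper.

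Here is an outline of the proof, with the sources of the ideas. Section \ref{preliminaries} collects known facts. The function $\rho_{\mathfrak l}$ is that of Benoist and Kobayashi \cite{BK}, and the term ``strongly tempered'' is from \cite{SV}.

In Section \ref{reformulations} we reduce the first two theorems to the construction of a natural splitting on coinvariants.

In Section \ref{partition} we construct the splitting formally. We start from the Euler--Poincar\'e expansion of the identity operator on the building, due to Meyer and Solleveld \cite{MS} and to Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV}. On a non-tempered representation its terms grow too fast. The new step is to regroup them separately over each point of $P\backslash G$, as in Banchoff's polyhedral Morse theory \cite{Ban}, using the Busemann function of that point. Positivity of $\re\lambda$ makes this function convex, and convexity forces all the large terms to cancel. A heuristic guide was the use of Kempf--Ness strata by McGerty and Nevins \cite{MN} to prove exactness of quantum Hamiltonian reduction.

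In Section \ref{convergence} we show that the surviving terms obey the tempered estimates. This finishes the proof of Theorems \ref{Ext vanishing} and \ref{constancy}.

In Section \ref{tempered} we show that the relative matrix coefficients of tempered representations are locally integrable functions, and apply the argument of \cite{GK} to them. Lemma \ref{nondegenerate} is a version for general pairs of \cite[Theorem 6.4.1]{SV}.

\section{Preliminaries and Notation}\label{preliminaries}

Let $q$ be the size of the residue field. All representations are smooth and complex. In Sections \ref{preliminaries}--\ref{tempered} the pair $(G,H)$ is strongly tempered. Let $\cB(G)$ be the extended Bruhat--Tits building, with an invariant metric $d$ and a base point $x_0$. Put $|x|:=d(x,x_0)$ and $|g|:=|gx_0|$.

\subsection{Representations}
We write $V_H$ for the coinvariants of a representation $V$ of $H$, and $H_i(H,V)$ for the derived functors. They commute with increasing unions, and
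\begin{equation}\label{duality}
\Ext^i_H(V,E^\vee)\cong H_i(H,V\otimes E)^* .
\end{equation}
If $R_\bullet\to V$ is a projective resolution, then $(R_\bullet\otimes E)_H$ computes $H_\bullet(H,V\otimes E)$.

Let $\fa_M^*$ be the real span of the $\FF$-rational characters of $M$. For $\lambda=\sum s_j\chi_j\in\fa^*_{M,\CC}$ put $m^\lambda:=\prod|\chi_j(m)|^{s_j}$, and extend this character to $P$. The space $I_P(\omega,\lambda)$ consists of the smooth functions $v$ on $G$, with values in $\omega$, such that
$$v(mng)=\delta_P(m)^{1/2}m^\lambda\omega(m)v(g).$$
The group $G$ acts by right translation. A real $\lambda$ is \emph{dominant} if it lies in the closed positive chamber of $P$. Let $K$ be a special maximal compact subgroup in good position. The formula $\int_K\langle v(k),v'(k)\rangle dk$ defines an invariant inner product on $I_P(\omega,0)$.

\begin{theorem}[{\cite{Kon}, \cite[III.4.1, IV.2.2]{Wa03}}]\label{Langlands}
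Every irreducible representation is a quotient of a standard module. Every standard module is a direct summand of a standard module $I_P(\omega,\lambda)$ with $\omega$ square-integrable modulo the center. For such $\omega$ there is an imaginary $\lambda'$ for which $I_P(\omega,\lambda')$ is irreducible and tempered.
\end{theorem}

Let $\Xi$ be the Harish-Chandra function of $G$. We use the following facts from \cite[II.1]{Wa03}. Translating the argument of $\Xi$ on either side by elements of a fixed compact set changes it by a bounded factor, and
\begin{equation}\label{doubling}
\int_K\Xi(g_1kg_2)\,dk=\Xi(g_1)\Xi(g_2).
\end{equation}
For $w,w'\in I_P(\omega,0)$ there are constants $C,n$ such that
\begin{equation}\label{HC bound}
\int_K|\langle w(k),w'(kg)\rangle|\,dk\leq C\,\Xi(g)(1+|g|)^n\qquad(g\in G).
\end{equation}
The absolute value is allowed inside the integral. Indeed, if $m$ is the $M$-component of $kg$, then temperedness of $\omega$ bounds the integrand by a constant times $\delta_P(m)^{1/2}\,\Xi_M(m)(1+|g|)^n$, and the integral of $\delta_P(m)^{1/2}\,\Xi_M(m)$ over $K$ is $\Xi(g)$.

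\begin{lemma}\label{integrable}
There is $\eps_0>0$ such that $\int_H\Xi(h)e^{\eps_0|h|}dh<\infty$.
\end{lemma}
\begin{proof}
By the Cartan decomposition, $H$ is the union of the sets $\Omega\gamma(\varpi)\Omega$, where $\Omega$ is a fixed compact set, $\varpi$ is a uniformizer and $\gamma\in X_*(S)$. Such a set has volume $O(q^{\rho_\fh(\gamma)})$. On it we have $|h|=O(1+|\gamma|)$ and $\Xi(h)=O((1+|\gamma|)^nq^{-\rho_\fg(\gamma)/2})$. By \eqref{ST} and homogeneity, $\rho_\fg(\gamma)/2-\rho_\fh(\gamma)\geq c|\gamma|$ for some $c>0$.
\end{proof}

\begin{theorem}[\cite{BD}]\label{Bernstein}
Subrepresentations of finitely generated representations of $H$ are finitely generated. The center $Z$ of a Bernstein component of $H$ is a finitely generated $\CC$-algebra, whose maximal ideals correspond to the cuspidal supports in the component. If $Q$ is a finitely generated representation in the component, then the fixed vectors in $Q$ of any compact open subgroup form a finitely generated $Z$-module.
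\end{theorem}

\begin{notation}
Let $Z$ be the center of the Bernstein component of the trivial representation of $H$, and let $\fm\subseteq Z$ be the annihilator of that representation. Let $\cC$ be the category of finite length representations in this component that are killed by a power of $\fm$.
\end{notation}

\begin{lemma}\label{growth}
Each matrix coefficient of an object $E$ of $\cC$ is $O((1+|h|)^n)$ for some $n$.
\end{lemma}
\begin{proof}
The irreducible objects of $\cC$ are subquotients of $C^\infty(P_H\backslash H)$, where $P_H$ is a minimal parabolic subgroup of $H$. So their matrix coefficients are bounded. Let $K'\subseteq H$ be a small compact open subgroup with an Iwahori decomposition, and let $e_{K'}$ be the operator of averaging over it. On $E^{K'}$, the operators $e_{K'}\gamma(\varpi)e_{K'}$, for $\gamma$ in a closed Weyl chamber of $X_*(S)$, form a representation of a finitely generated commutative monoid. Their powers are bounded on each irreducible constituent, so their eigenvalues have absolute value at most $1$. Their norms therefore grow polynomially in $\gamma$, and the Cartan decomposition gives the lemma.
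\end{proof}

\subsection{Buildings}
For an integer $r\geq1$ and $x\in\cB(G)$, let $U_x^{(r)}$ be the compact open subgroup that Schneider and Stuhler attach to the facet of $x$. We recall its properties from \cite[I.2]{SS}.
\begin{itemize}
\item $U_x^{(r)}$ fixes $x$, and $gU^{(r)}_xg^{-1}=U^{(r)}_{gx}$. As $r$ grows, these groups decrease and form a basis of neighborhoods of $1$.
\item If $x$ lies in the closure of the facet of $x'$, then $U^{(r)}_x\subseteq U^{(r)}_{x'}$.
\item Let $x$ lie in the apartment of a maximal split torus $T$. Then $U_x^{(r)}$ has an Iwahori decomposition with respect to every parabolic subgroup containing $T$. Its factors are generated by a subgroup of $Z_G(T)$ that is independent of $x$, and by the subgroups $U_{\alpha,(r-\alpha(x))+}$ in the decreasing filtrations of the root groups.
\end{itemize}
Let $e_x^{(r)}$ be the operator of averaging over $U_x^{(r)}$.

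\begin{lemma}\label{three points}
Let $r'\geq r$, and let $x,y,y'$ lie in one apartment. Suppose that every root $\alpha$ satisfies $\alpha(y'-x)\leq0$ or $\alpha(y'-y)\leq r-r'$. Then
$$e_x^{(r)}e_{y'}^{(r)}e_y^{(r')}=e_x^{(r)}e_y^{(r')}.$$
\end{lemma}
\begin{proof}
Decompose $U_{y'}^{(r)}$ with respect to the parabolic subgroup defined by $y'-x$. The factor that involves $Z_G(T)$ and the roots with $\alpha(y'-x)\leq0$ lies in $U_x^{(r)}$. By hypothesis the other factor lies in $U_y^{(r')}$. Thus $U_{y'}^{(r)}\subseteq U_x^{(r)}U_y^{(r')}$. Both sides of the identity are therefore given by the unique probability measure on $U_x^{(r)}U_y^{(r')}$ that is left $U_x^{(r)}$-invariant and right $U_y^{(r')}$-invariant.
\end{proof}

Choose a minimal parabolic subgroup $P_0=M_0N_0\subseteq P$ with $M_0\subseteq M$, and assume that $x_0$ lies in the apartment $A_0$ of $M_0$. We normalize the action so that $m\in M_0$ translates $A_0$ by a vector $\nu(m)$ with $q^{\langle\lambda,\nu(m)\rangle}=m^\lambda$. Every point of $\cB(G)$ has the form $nx$ with $n\in N_0$ and a unique $x\in A_0$. For $\lambda\in\fa_{M,\CC}^*$ define
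$$b_\lambda(nx):=-\langle\lambda,x-x_0\rangle .$$

\begin{lemma}\label{Busemann}
The function $b_\lambda$ is linear in $\lambda$ and affine on each closed facet. For real $\lambda$ it is Lipschitz, with constant $O(|\lambda|)$. It satisfies
$$q^{b_\lambda(px)}=p^{-\lambda}q^{b_\lambda(x)}\qquad(p\in P).$$
If $\lambda$ is dominant, then $b_\lambda$ is convex along geodesics.
\end{lemma}
\begin{proof}
The retraction $nx\mapsto x$ is affine on facets and does not increase distances, which gives the first assertions. Let $\lambda\neq0$ be dominant, and consider the ray from $x_0$ in the direction of $\lambda$. Each element of $N_0$ fixes a parallel ray pointwise. Hence $b_\lambda$ is $|\lambda|$ times the Busemann function of the ray, and is convex since $\cB(G)$ is a CAT(0) space. The group $P$ fixes the endpoint of the ray, so it shifts $b_\lambda$ by a homomorphism $P\to\RR$. This homomorphism is trivial on root groups and has the stated value on $M_0$. The formula for general $\lambda$ follows by linearity.
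\end{proof}

The same construction, for $H$ viewed as a parabolic subgroup of itself, gives functions $b^H_\mu$ on $\cB(H)$ for $\mu\in\fa^*_{H,\CC}$. They are affine on apartments.

\begin{theorem}[{\cite[Theorem 2.2.1]{Lan}}]\label{Landvogt}
There is an $H$-equivariant embedding $\cB(H)\to\cB(G)$ that maps each apartment affinely into an apartment, compatibly with the inclusions of split tori.
\end{theorem}

\begin{notation}
Fix such an embedding, and write $\cB$ for its image. A \emph{cell} is a non-empty intersection of a facet of $\cB(H)$ with a facet of $\cB(G)$. We write $\sigma\leq\tau$ if $\sigma\subseteq\bar\tau$, and $x_\sigma$ for the barycenter of $\sigma$.
\end{notation}

In each apartment of $\cB$ the cells are the faces of a locally finite hyperplane arrangement. They are bounded, because $\rho_\fg(\gamma)>0$ for $\gamma\neq0$. Any two cells lie in a common apartment. The group $H$ has finitely many orbits on the set of cells, and the stabilizers $H_\sigma$ are compact and open.

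When $r$ is fixed we omit it. We write $U_\sigma$ and $e_\sigma$ for $U_x$ and $e_x$, where $x\in\sigma$ is arbitrary. The group $U_\sigma$ fixes $\bar\sigma$ pointwise, and $U_\sigma\subseteq U_\tau$ if $\sigma\leq\tau$.

\begin{definition}
For a cell $\tau$ and a point $y\in\cB$, let $\tau y$ be the cell that contains $x+s(y-x)$ for $x\in\tau$ and small $s>0$. It does not depend on $x$, and $\tau\leq\tau y$.
\end{definition}

Lemma \ref{three points}, applied with $r'=r$ and $y'=x+s(y-x)$, gives
\begin{equation}\label{radial}
e_\tau e_y=e_\tau e_{\tau y}e_y=e_{\tau y}e_y .
\end{equation}

The next lemma is a variant of the stabilization lemmas of \cite{MS} and \cite{BKV}.

\begin{lemma}\label{stabilization}
Fix $r$, and let $v$ be a vector in a smooth representation of $G$. There is a bounded set $\Omega\subseteq\cB$ such that for each $x\in\cB$ some $y'\in\Omega$ satisfies $e_xv=e_xe_{y'}v$.
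\end{lemma}
\begin{proof}
Choose $y\in\cB$ and $r'\geq r$ such that $U_y^{(r')}$ fixes $v$. Let $A$ be an apartment of $\cB$ containing $x$ and $y$. It lies in an apartment of $\cB(G)$. Consider the polyhedron of points $y'\in A$ such that
$$\alpha(y'-y)\leq\max\big(\alpha(x-y),\,r-r'\big)\quad\text{for all roots $\alpha$ of $G$}.$$
It contains $x$, and the point $y$ violates each inequality by at most $r'-r$. Hoffman's bound \cite{Hof} says that the distance from a point to a non-empty polyhedron is at most a constant times the largest violation, where the constant depends only on the linear parts of the inequalities. Here the linear parts are the weights of $S$ on $\fg$, up to conjugation by $H$. So the polyhedron contains a point $y'$ whose distance from $y$ is bounded independently of $x$. Now apply Lemma \ref{three points}.
\end{proof}

\begin{definition}
Let $\eta$ be a real function on $\cB$ that is affine on each closed cell. For a cell $\tau$, let $\tp_\eta(\tau)\leq\tau$ be the cell whose closure is the set where $\eta|_{\bar\tau}$ attains its maximum. For $y\in\cB$ and cells $\sigma\leq\kappa$, put
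$$N_{\eta,y}(\sigma,\kappa):=\sum_{\tau:\ \tau y=\kappa,\ \tp_\eta(\tau)=\sigma}(-1)^{\dim\tau}.$$
\end{definition}

The proof of the following combinatorial statement is deferred to Appendix \ref{Euler}.

\begin{proposition}\label{cancellation}
\begin{enumerate}
\item The sum $\sum_{\sigma\leq\kappa}N_{\eta,y}(\sigma,\kappa)$ equals $1$ if $y\in\kappa$, and $0$ otherwise.
\item If $\eta$ is convex and $N_{\eta,y}(\sigma,\kappa)\neq0$, then $\eta(x_\sigma)\leq\eta(y)$.
\end{enumerate}
\end{proposition}

\section{Reformulations of the problem}\label{reformulations}

Fix $P$, $\omega$ and a unitary character $\chi_0$ of $H$. For $z=(\lambda,\mu)\in\fa^*_{M,\CC}\times\fa^*_{H,\CC}$, let $V_z$ be the space $I_P(\omega,\lambda)$ with the action
$$(h\cdot v)(g)=\chi_0(h)h^\mu v(gh)\qquad(h\in H).$$
Elements of $G$, and in particular the operators $e_x$, continue to act by untwisted translation. Every smooth character of $H$ has the form $h\mapsto\chi_0(h)h^\mu$ for suitable $\chi_0$ and $\mu$. Let $\mathcal D$ be the convex set of all $z$ with $\re\lambda$ dominant. By \eqref{duality}, we must show that $H_i(H,V_z)=0$ for $i>0$ and $z\in\mathcal D$, and that $\dim(V_z)_H$ is constant on $\mathcal D$.

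We first identify the spaces $V_z$ with the unitary representation $V_0$. For $g\in G$ and $x\in\cB$ put
$$\eta^z_g(x):=b_\lambda(gx)+b^H_\mu(x),\qquad (t_xv)(g):=q^{\eta^z_g(x)}v(g).$$
By Lemma \ref{Busemann}, $t_x$ is a linear isomorphism $V_z\to V_0$. It commutes with the elements of $G$ that fix $x$, and
\begin{equation}\label{t equivariant}
t_{hx}(h\cdot v)=h\cdot t_xv\qquad(h\in H).
\end{equation}
We abbreviate $t_{x_\sigma}$ to $t_\sigma$.

\begin{notation}
Fix $r$. Put
$$V_z^{(r)}:=\sum_\sigma V_z^{U_\sigma},\qquad C:=\bigoplus_\sigma V_0^{U_\sigma},$$
where $\sigma$ runs over the cells. We write $(\sigma,a)$ for a vector $a$ in the summand of $C$ indexed by $\sigma$, and let $H$ act by $h(\sigma,a)=(h\sigma,h\cdot a)$. Define an $H$-equivariant surjection
$$p_z:C\to V^{(r)}_z,\qquad(\sigma,a)\mapsto t_\sigma^{-1}a .$$
\end{notation}

The representation $C$ does not depend on $z$. If $\sigma_1,\dots,\sigma_k$ represent the $H$-orbits of cells, then for any representation $E$ of $H$,
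\begin{equation}\label{C coinvariants}
(C\otimes E)_H=\bigoplus_j\big(V_0^{U_{\sigma_j}}\otimes E\big)_{H_{\sigma_j}} .
\end{equation}
This is an exact functor of $E$, and it is finite dimensional when $E$ is admissible. The subrepresentations $V_z^{(r)}$ are finitely generated and increase with $r$, and their union is $V_z$.

\begin{theorem}\label{main goal}
Fix $r$ and a real point $z_0\in\mathcal D$. There is $\eps>0$ such that for all $z$ with $|\re z-z_0|<\eps$ there are linear maps
$$\iota_{z,E}:(V_z\otimes E)_H\to(C\otimes E)_H\qquad(E\in\cC)$$
with the following properties.
\begin{enumerate}
\item They are natural in $E$.
\item The composition
$$(V^{(r)}_z\otimes E)_H\longrightarrow(V_z\otimes E)_H\xrightarrow{\ \iota_{z,E}\ }(C\otimes E)_H\xrightarrow{\ p_z\ }(V_z^{(r)}\otimes E)_H$$
is the identity.
\item The endomorphism $\iota_{z,\CC}\circ p_z$ of the finite dimensional space $C_H$ depends continuously on $z$.
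\end{enumerate}
\end{theorem}

\begin{proof}[Proof that Theorem \ref{main goal} implies Theorem \ref{constancy}]
By (2), $\iota_{z,\CC}\circ p_z$ is an idempotent of rank $d_r(z):=\dim(V_z^{(r)})_H$. By (3), the function $d_r$ is locally constant on $\mathcal D$, hence constant. Again by (2), the map $(V_z^{(r)})_H\to(V_z)_H$ is injective. The space $(V_z)_H$ is the increasing union of the images of these maps. So its dimension is $\sup_rd_r(z)$, which is constant on $\mathcal D$.
\end{proof}

\begin{proof}[Proof that Theorem \ref{main goal} implies Theorem \ref{Ext vanishing}]
Fix $z\in\mathcal D$ and $r$, and put $T_i(E):=H_i(H,V_z^{(r)}\otimes E)$. It suffices to show that $T_i$ vanishes on $\cC$ for $i>0$. One then takes $E=\CC$ and passes to the union over $r$. By (1) and (2), the restriction of $T_0$ to $\cC$ is a direct summand of the exact functor \eqref{C coinvariants}. So it is exact.

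Let $E\in\cC$ and $i>0$. We claim that there is a surjection $E'\to E$ in $\cC$ that induces the zero map on $T_i$. Choose a surjection $Q\to E$, where $Q$ is a finitely generated projective object of the Bernstein component. It factors through $Q/\fm^jQ$ for some $j$. By Theorem \ref{Bernstein}, each $Q/\fm^lQ$ lies in $\cC$, and $V_z^{(r)}$ has a resolution $R_\bullet$ by finitely generated projectives. The complex $L_\bullet:=(R_\bullet\otimes Q)_H$ consists of finitely generated $Z$-modules. It is exact in positive degrees because $Q$ is projective, and $L_\bullet/\fm^lL_\bullet$ computes $T_\bullet(Q/\fm^lQ)$. By the Artin--Rees lemma there is $l\geq j$ with
$$\partial L_i\cap\fm^lL_{i-1}\subseteq\fm^j\partial L_i .$$
If $c\in L_i$ is a cycle modulo $\fm^l$, then $c$ is the sum of an element of $\fm^jL_i$ and a cycle of $L_\bullet$, and that cycle is a boundary. Thus $T_i(Q/\fm^lQ)\to T_i(Q/\fm^jQ)$ is zero, and $E':=Q/\fm^lQ$ proves the claim.

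Let $E''\in\cC$ be the kernel of $E'\to E$. By the claim, $T_i(E)$ embeds in the kernel of $T_{i-1}(E'')\to T_{i-1}(E')$. For $i=1$ this kernel is zero by the exactness of $T_0$. For $i>1$ it is zero by induction on $i$.
\end{proof}

\section{A partition of unity adapted to a standard module}\label{partition}

Fix $r$ and a real point $z_0\in\mathcal D$, and put $\eta_g:=\eta_g^{z_0}$. By Lemma \ref{Busemann}, each $\eta_g$ is a convex function on $\cB$ that is affine on closed cells. It has the following transformation properties.
\begin{itemize}
\item For $p\in P$, the difference $\eta_{pg}-\eta_g$ is constant.
\item For $h\in H$, the difference $\eta_g(hx)-\eta_{gh}(x)$ is independent of $x$.
\item For $u\in U_\tau$, the functions $\eta_{gu}$ and $\eta_g$ agree on $\bar\tau$.
\end{itemize}
For $\sigma\leq\tau$, let $m_{\sigma,\tau}$ be the characteristic function of the set
$$\{g\in G\mid\tp_{\eta_g}(\tau)=\sigma\}.$$
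It is left $P$-invariant and right $U_\tau$-invariant. So multiplication by $m_{\sigma,\tau}$ is an operator on each $V_z$, and it commutes with $e_\tau$.

\begin{definition}
For a cell $\sigma$ define
$$u_\sigma:=\sum_{\tau\geq\sigma}(-1)^{\dim\tau}\,m_{\sigma,\tau}\,e_\tau\ :\ V_z\to V_z^{U_\sigma}.$$
\end{definition}

Since $m_{h\sigma,h\tau}(g)=m_{\sigma,\tau}(gh)$, and since $e_\tau e_\sigma=e_\tau$ for $\tau\geq\sigma$, we have
\begin{equation}\label{u equivariant}
u_{h\sigma}(h\cdot v)=h\cdot u_\sigma v\quad(h\in H),\qquad u_\sigma e_\sigma=u_\sigma .
\end{equation}

Let $y\in\cB$ and $v\in V_z^{U_y}$. For $\sigma\leq\kappa$ put
$$N_{\sigma,\kappa}(g):=N_{\eta_g,y}(\sigma,\kappa),\qquad v_{\sigma,\kappa}:=N_{\sigma,\kappa}\,e_\kappa v .$$
The function $N_{\sigma,\kappa}$ is left $P$-invariant and right $U_\kappa$-invariant, because $N_{\eta,y}(\sigma,\kappa)$ depends on $\eta$ only through $\eta|_{\bar\kappa}$. Hence $v_{\sigma,\kappa}\in V_z^{U_\kappa}\subseteq V_z^{U_\sigma}$.

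\begin{lemma}\label{double sum}
We have
$$\sum_{\kappa\geq\sigma}v_{\sigma,\kappa}=u_\sigma v,\qquad
\sum_{\sigma\leq\kappa}v_{\sigma,\kappa}=\begin{cases}v&\text{if }y\in\kappa,\\0&\text{otherwise.}\end{cases}$$
\end{lemma}
\begin{proof}
By \eqref{radial}, $e_\tau v=e_{\tau y}v$. Grouping the terms of $u_\sigma v$ according to $\kappa=\tau y$ gives the first formula. The second follows from Proposition \ref{cancellation}(1), since $e_\kappa v=v$ when $y\in\kappa$.
\end{proof}

Formally, then, $\sum_\sigma u_\sigma v=v$. We now show that this series converges in coinvariants.

\section{Convergence -- proof of Theorem \ref{main goal}}\label{convergence}

Let $\|\cdot\|$ be the norm on $V_0$.

\begin{proposition}\label{estimate}
There is $\eps>0$ with the following property. Let $y\in\cB$, $w\in V_0^{U_y}$ and $n\geq0$, and put $v=t_y^{-1}w\in V_z^{U_y}$. Then the series
$$\sum_{\sigma\leq\kappa}(1+|x_\sigma|)^n\,\|t_\sigma v_{\sigma,\kappa}\|,$$
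taken over all pairs of cells $\sigma\leq\kappa$, is dominated for $|\re z-z_0|<\eps$ by a convergent series independent of $z$.
\end{proposition}
\begin{proof}
The group $U_\kappa$ fixes $x_\sigma$, so $e_\kappa$ commutes with $t_\sigma$. It also commutes with $N_{\sigma,\kappa}$. Therefore
\begin{equation}\label{term}
t_\sigma v_{\sigma,\kappa}=e_\kappa(\varphi w),\qquad\varphi(g):=N_{\sigma,\kappa}(g)\,q^{\eta^z_g(x_\sigma)-\eta^z_g(y)} .
\end{equation}
Here $\varphi$ is a locally constant function on $P\backslash G$. The functions $N_{\sigma,\kappa}$ are uniformly bounded. If $N_{\sigma,\kappa}(g)\neq0$, then $\eta^{z_0}_g(x_\sigma)\leq\eta_g^{z_0}(y)$ by Proposition \ref{cancellation}(2). This is the only place where dominance is used. Since $\eta^z_g$ is linear in $z$, the Lipschitz bound of Lemma \ref{Busemann} gives
$$\sup|\varphi|\leq C_1\,e^{c\,\eps\,d(x_\sigma,y)},$$
where $C_1$ and $c$ depend only on $G$, $H$ and the embedding of buildings.

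Write $\kappa=h\sigma_j$ with $h\in H$. The norm of $e_\kappa(\varphi w)$ is the supremum of $|\langle\varphi w,h\cdot w'\rangle|$ over the unit vectors $w'$ of the finite dimensional space $V_0^{U_{\sigma_j}}$. We have
$$|\langle\varphi w,h\cdot w'\rangle|\leq\sup|\varphi|\int_K|\langle w(k),w'(kh)\rangle|\,dk .$$
Expand $w'$ in an orthonormal basis and apply \eqref{HC bound}. Both $|x_\sigma|$ and $d(x_\sigma,y)$ are at most $|h|+O(1)$. We obtain
$$(1+|x_\sigma|)^n\,\|t_\sigma v_{\sigma,\kappa}\|\leq C_2\,\Xi(h)(1+|h|)^{n'}e^{c\,\eps|h|},$$
with $C_2$ and $n'$ independent of $\sigma$, $\kappa$ and $z$. Each cell has a bounded number of faces, and the groups $H_{\sigma_j}$ are compact and open. So the sum of these bounds is at most a constant times
$$\int_H\Xi(h)(1+|h|)^{n'}e^{c\,\eps|h|}dh .$$
By Lemma \ref{integrable} this is finite when $c\,\eps<\eps_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main goal}]
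Take $\eps$ from Proposition \ref{estimate}, and let $E\in\cC$. Fix a norm on the finite dimensional space $(C\otimes E)_H$, and denote classes in coinvariants by square brackets. For each $f\in E$ there are constants $C_f$ and $n$ such that
\begin{equation}\label{class bound}
\big\|[(\sigma,a)\otimes f]\big\|\leq C_f\,(1+|x_\sigma|)^n\,\|a\|\qquad(a\in V_0^{U_\sigma}).
\end{equation}
To see this, choose an open subgroup $K'\subseteq\bigcap_jH_{\sigma_j}$ that acts trivially on every $V_0^{U_{\sigma_j}}$. If $\sigma=h\sigma_j$, then the class equals $[(\sigma_j,h^{-1}\cdot a)\otimes e_{K'}h^{-1}f]$. Now $\|h^{-1}\cdot a\|=\|a\|$, and the vector $e_{K'}h^{-1}f\in E^{K'}$ grows polynomially in $|h|$ by Lemma \ref{growth}.

For $v\in V_z$ and $f\in E$ define
\begin{equation}\label{iota}
\iota_{z,E}[v\otimes f]:=\sum_\sigma\big[(\sigma,t_\sigma u_\sigma v)\otimes f\big].
\end{equation}
If $v\in V_z^{U_y}$ for some $y\in\cB$, this series converges absolutely by Lemma \ref{double sum}, Proposition \ref{estimate} and \eqref{class bound}.

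Now let $v$ be arbitrary, and let $\Omega$ be given by Lemma \ref{stabilization}. For each $\sigma$ there is $y'\in\Omega$ with $e_\sigma v=e_\sigma e_{y'}v$, and then $u_\sigma v=u_\sigma e_{y'}v$ by \eqref{u equivariant}. Since $\Omega$ meets only finitely many cells, only finitely many vectors $e_{y'}v$ occur. The previous case applies to each of them, so the series again converges absolutely.

By \eqref{t equivariant} and \eqref{u equivariant}, replacing $v\otimes f$ by $h\cdot v\otimes hf$ permutes the terms of \eqref{iota}. So $\iota_{z,E}$ is well defined on coinvariants. It is natural in $E$ term by term, which proves (1).

For (2) it suffices to take $v\in V_z^{U_y}$. In the finite dimensional space $(V_z^{(r)}\otimes E)_H$, Lemma \ref{double sum} gives
$$p_z\,\iota_{z,E}[v\otimes f]=\sum_\sigma\sum_{\kappa\geq\sigma}[v_{\sigma,\kappa}\otimes f]=\sum_\kappa\sum_{\sigma\leq\kappa}[v_{\sigma,\kappa}\otimes f]=[v\otimes f].$$
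The change in the order of summation is justified by Proposition \ref{estimate} and \eqref{class bound}.

For (3), let $w\in V_0^{U_{\sigma_j}}$, $y=x_{\sigma_j}$ and $v=t_y^{-1}w$. Then
$$\iota_{z,\CC}\,p_z[(\sigma_j,w)]=\sum_{\sigma\leq\kappa}[(\sigma,t_\sigma v_{\sigma,\kappa})].$$
Each term is continuous in $z$ by \eqref{term}, and the series converges uniformly by Proposition \ref{estimate}.
\end{proof}

This completes the proof of Theorems \ref{Ext vanishing} and \ref{constancy}.

\section{Tempered representations -- proof of Theorem \ref{generic trick}}\label{tempered}

Let $\pi$ be an irreducible tempered representation of $G$. By Lemma \ref{integrable}, the integral
$$B(v,w):=\int_H\langle\pi(h)v,w\rangle\,dh\qquad(v\in\pi,\ w\in\pi^\vee)$$
converges absolutely. It is $H$-invariant in each variable.

\begin{lemma}\label{nondegenerate}
If $B(v,w)=0$ for all $w$, then $v$ has image zero in $\pi_H$. Consequently $\dim\pi_H$ equals the rank of $B$.
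\end{lemma}
\begin{proof}
Apply the construction above with $P=G$, $\omega=\pi$, $\chi_0=1$ and $z=z_0=0$. Take $r$ so large that $v\in V_0^{(r)}$. Here $\eta_g=0$, so $\tp_{\eta_g}(\tau)=\tau$ and $u_\sigma=(-1)^{\dim\sigma}e_\sigma$. By \eqref{iota}, the $j$-th component of $\iota_{0,\CC}[v]$ in \eqref{C coinvariants} is
$$\pm\sum_{h\in H/H_{\sigma_j}}[e_{\sigma_j}\pi(h)^{-1}v]\in(\pi^{U_{\sigma_j}})_{H_{\sigma_j}} .$$
Every functional on this space is given by a vector $w\in\pi^\vee$ that is fixed by $U_{\sigma_j}$ and $H_{\sigma_j}$. Its value on the sum is $\pm B(v,w)/\operatorname{vol}(H_{\sigma_j})=0$. Thus $\iota_{0,\CC}[v]=0$, and $[v]=0$ by Theorem \ref{main goal}(2).
\end{proof}

Write $v^H$ for the functional $B(v,\cdot)$ on $\pi^\vee$, and $w^H$ for the functional $B(\cdot,w)$ on $\pi$. Let $\Sc(G)$ be the space of locally constant compactly supported functions on $G$. For $f\in\Sc(G)$ we have $\pi(f)v^H\in\pi$. Define a distribution on $G$ by
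$$\xi_{v,w}(f):=w^H\big(\pi(f)v^H\big).$$

\begin{lemma}\label{locally integrable}
The distribution $\xi_{v,w}$ is given by a locally integrable function $\Phi$ that satisfies $\Phi(h_1gh_2)=\Phi(g)$ for all $h_1,h_2\in H$ and all $g\in G$.
\end{lemma}
\begin{proof}
Let $\Omega\subseteq G$ be compact. By \eqref{HC bound} and \eqref{doubling},
$$\int_\Omega|\langle\pi(h_1gh_2)v,w\rangle|\,dg\leq C_\Omega\,\Xi(h_1)\Xi(h_2)(1+|h_1|+|h_2|)^n .$$
The right side is integrable on $H\times H$. Therefore
$$\Phi(g):=\int_{H\times H}\langle\pi(h_1gh_2)v,w\rangle\,dh_1dh_2$$
converges absolutely for almost every $g$, and is locally integrable. Since $H$ is unimodular, both the set of convergence and the value of the integral are bi-$H$-invariant. We put $\Phi=0$ outside this set. Write the finite rank operator $\pi(f)$ as $\sum_i\langle\cdot,w_i\rangle v_i$. By Fubini's theorem,
$$\int_Gf(g)\Phi(g)\,dg=\sum_iB(v,w_i)B(v_i,w)=\xi_{v,w}(f).\qedhere$$
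\end{proof}

\begin{proof}[Proof of Theorem \ref{generic trick}]
By Theorems \ref{Langlands} and \ref{constancy}, it is enough to treat an irreducible tempered $\pi$. By Lemma \ref{nondegenerate}, we must show that $B$ has rank at most one.

Put $f^\vartheta:=f\circ\vartheta$. Being an anti-involution of a unimodular group, $\vartheta$ preserves Haar measure. By hypothesis and Lemma \ref{locally integrable}, $\Phi\circ\vartheta=\Phi$ almost everywhere. Hence
\begin{equation}\label{symmetric}
\xi_{v,w}(f_1*f_2)=\xi_{v,w}(f_2^\vartheta*f_1^\vartheta)\qquad(f_1,f_2\in\Sc(G)).
\end{equation}
We may assume that $B\neq0$. Fix $w$ with $w^H\neq0$, and let $v$ be any vector with $v^H\neq0$. The $G$-map $\Sc(G)\to\pi$, $f\mapsto\pi(f)v^H$, is non-zero, hence onto. Since $\pi$ is irreducible, $f$ lies in its kernel if and only if $\xi_{v,w}(f_1*f)=0$ for all $f_1$. By \eqref{symmetric} and surjectivity, this holds if and only if $w^H\circ\pi(f^\vartheta)=0$. The last condition does not involve $v$. So all the maps $f\mapsto\pi(f)v^H$ with $v^H\neq0$ have the same kernel. By Schur's lemma they are proportional, and so are the functionals $v^H$.
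\end{proof}

\section{Proofs of the corollaries}\label{corollaries}

\begin{proof}[Proof of Corollary \ref{bound}]
By Theorem \ref{Langlands}, $\pi$ is a quotient of a standard module $I_P(\omega,\lambda)$ with $\omega$ square-integrable modulo the center, and some $\pi':=I_P(\omega,\lambda')$ with imaginary $\lambda'$ is irreducible and tempered. By Theorem \ref{constancy} these two induced representations have the same multiplicity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{branching}]
Embed $H$ diagonally in $G\times H$. The hypothesis says that $\rho_{\fg/\fh}(\gamma)>0$ for $\gamma\neq0$. Since $\rho_{\fg\oplus\fh}=2\rho_\fh+\rho_{\fg/\fh}$, the pair $(G\times H,H)$ is strongly tempered. The product $I\boxtimes J$ is a standard module of $G\times H$, and $\Ext^i_H(I,J^\vee)\cong\Ext^i_H(I\boxtimes J,\CC)$ by \eqref{duality}. Now apply Theorems \ref{Ext vanishing} and \ref{constancy}.
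\end{proof}

\begin{proof}[Proof of Corollary \ref{GGP}]
The quotient of the two Lie algebras contains the faithful representation $V$ of $G(V)$. So Corollary \ref{branching} applies, and the pair $(G(W)\times G(V),G(V))$ is strongly tempered. It remains to find an anti-involution as in Theorem \ref{generic trick}.

Let $\Omega\subseteq G(W)$ be the set of $x$ for which $e$ is a cyclic vector. It is Zariski open. It is non-empty over an algebraic closure: take $x$ with distinct eigenvalues, and conjugate it so that $e$ has a non-zero component in every eigenspace. As $G(W)$ is smooth and connected, the complement of $\Omega$ has measure zero.

For a Laurent polynomial $a=\sum a_kt^k$ over $\KK$, put $a^\dagger:=\sum\bar a_kt^{-k}$. For $x\in G(W)$ we have
$$\langle a^\dagger(x)e,\,b^\dagger(x)e\rangle=\langle b(x)e,\,a(x)e\rangle .$$
If $x\in\Omega$, it follows from non-degeneracy that $T_x:a(x)e\mapsto a^\dagger(x)e$ is a well defined conjugate-linear involution of $W$. It satisfies
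$$\langle T_xu,T_xu'\rangle=\langle u',u\rangle,\qquad T_xe=e,\qquad T_xxT_x=x^{-1}.$$
In the orthogonal case $\det T_x=\pm1$ is a regular function of $x$ on the irreducible variety $\Omega$, so it is constant.

Fix $x_1\in\Omega$, and put $T:=T_{x_1}$ and $\vartheta_0(x):=Tx^{-1}T$. This is an anti-involution of $G(W)$ that preserves $G(V)$. For $x\in\Omega$ the element $TT_x$ lies in $G(V)$, and it conjugates $x$ to $\vartheta_0(x)$.

Define $\vartheta(g_1,g_2):=(\vartheta_0(g_1),\vartheta_0(g_2))$ on $G(W)\times G(V)$, and put $x=g_2^{-1}g_1$. The double coset of $(g_1,g_2)$ contains $(x,1)$, and the double coset of $\vartheta(g_1,g_2)$ contains $(\vartheta_0(x),1)$. These double cosets coincide whenever $x\in\Omega$, hence for almost all $(g_1,g_2)$. Theorem \ref{generic trick} now gives $\dim\Hom_{G(V)}(I,J^\vee)\leq1$.

For the last assertion, write $\pi$ as a quotient of some $I$ and $\pi'^\vee$ as a quotient of some $J$. Then $\Hom_{G(V)}(\pi,\pi')$ embeds in $\Hom_{G(V)}(I,J^\vee)$.
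\end{proof}

\appendix
\section{Two Euler characteristic computations}\label{Euler}

We prove Proposition \ref{cancellation}, writing $N$ for $N_{\eta,y}$. Let $\Eu$ be the Euler characteristic of semialgebraic sets \cite[Chapter 4]{vdD}. It is additive, and it equals $(-1)^k$ on a relatively open convex polyhedron of dimension $k$. So it is $1$ on a compact convex polytope, and $0$ on a half-open interval, bounded or not. If all the fibers of a semialgebraic map have Euler characteristic zero, then so does its domain.

Choose an apartment of $\cB$ containing $\kappa$ and $y$, and let $L$ be the affine span of $\kappa$ in it. If $y\notin L$, then no cell $\tau$ has $\tau y=\kappa$, and both assertions are clear. So assume that $y\in L$. Write
$$\bar\kappa=\{x\in L\mid\ell_j(x)\geq0\text{ for all }j\},$$
where the affine functions $\ell_j$ define the faces of codimension one. A face $\tau\leq\kappa$ satisfies $\tau y=\kappa$ exactly when $\ell_j(y)>0$ for every $j$ with $\ell_j|_\tau=0$. The union of these faces is the set $D\subseteq L$ defined by
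\begin{equation}\label{D}
\ell_j(x)\geq0\ \text{ if }\ell_j(y)>0,\qquad\ell_j(x)>0\ \text{ if }\ell_j(y)\leq0 .
\end{equation}

\subsection{Proof of part (1)}
Every cell has exactly one top face, so the sum in question is $\Eu(D)$. If $y\in\kappa$, then $D=\bar\kappa$ and $\Eu(D)=1$.

Otherwise $\ell_j(y)\leq0$ for some $j$, and $y\notin D$. Consider a ray $y+su$, $s>0$. A condition in \eqref{D} of the first kind is either vacuous on the ray or has the form $s\leq s_j$. A condition of the second kind is either never satisfied on the ray or has the form $s>s_j$. Since $D$ is bounded, it meets the ray in the empty set or in an interval $(s',s'']$. Projecting radially from $y$ gives $\Eu(D)=0$.

\subsection{Proof of part (2)}
Suppose that $N(\sigma,\kappa)\neq0$. Then $\eta$ takes a constant value $c$ on $\sigma$. Assume, for a contradiction, that $\eta(y)<c$. We may take $\sigma$ maximal among the faces of $\kappa$ on which $\eta\equiv c$ and for which $N(\sigma,\kappa)\neq0$. Then
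\begin{equation}\label{cumulative}
N(\sigma,\kappa)=\sum_{\substack{\sigma\leq\sigma'\leq\kappa\\ \eta|_{\sigma'}\equiv c}}N(\sigma',\kappa)=\sum_{\substack{\tau\subseteq D,\ \tau\geq\sigma\\ \eta|_\tau\leq c}}(-1)^{\dim\tau}.
\end{equation}

Make $L$ into a vector space with origin $x_\sigma$. Let $\ell$ be the linear form on $L$ that agrees with $\eta-c$ on $\kappa$. The function $\eta-c$ is convex on $L$ and agrees with $\ell$ on an open set, so it is at least $\ell$ everywhere. In particular $\ell(y)<0$.

Let $\mathcal J$ be the set of $j$ with $\ell_j|_\sigma=0$. For $j\in\mathcal J$ the function $\ell_j$ is linear. Let $\widehat D$ be the cone defined by those conditions \eqref{D} that have $j\in\mathcal J$. It is the disjoint union of the relatively open cones $\widehat\tau:=\RR_{>0}\,\tau$, over the faces $\tau\subseteq D$ with $\tau\geq\sigma$.

If $\ell\leq0$ on $\tau$, then $\widehat\tau\cap\{\ell\leq0\}=\widehat\tau$ has Euler characteristic $(-1)^{\dim\tau}$. Otherwise this intersection is empty, or it is the disjoint union of two relatively open cones of consecutive dimensions. In both cases its Euler characteristic is $0$. By \eqref{cumulative},
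$$N(\sigma,\kappa)=\Eu\big(\widehat D\cap\{\ell\leq0\}\big).$$

Finally, intersect this set with a line $x+sy$, $s\in\RR$. The condition $\ell\leq0$ has the form $s\geq s_0$, because $\ell(y)<0$. The condition with index $j\in\mathcal J$ has the form $s\geq s_j$ if $\ell_j(y)>0$, and the form $s<s_j$ if $\ell_j(y)<0$. It does not involve $s$ if $\ell_j(y)=0$. So the intersection is empty or is an interval $[s',s'')$ with $s''\leq\infty$. Projecting along $y$ gives $N(\sigma,\kappa)=0$, a contradiction. \qed

\begin{thebibliography}{AGRS}

\bibitem[AAG]{AAG} A. Aizenbud, N. Avni, D. Gourevitch, {\it Spherical pairs over close local fields}. Comment. Math. Helv. \textbf{87} (2012), 929--962.

\bibitem[AGRS]{AGRS} A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, {\it Multiplicity one theorems}. Ann. of Math. \textbf{172} (2010), 1407--1434.

\bibitem[Ban]{Ban} T. Banchoff, {\it Critical points and curvature for embedded polyhedra}. J. Differential Geom. \textbf{1} (1967), 245--256.

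\bibitem[BD]{BD} J. Bernstein (r\'edig\'e par P. Deligne), {\it Le ``centre'' de Bernstein}. In: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, Paris, 1984.

\bibitem[BK]{BK} Y. Benoist, T. Kobayashi, {\it Tempered reductive homogeneous spaces}. J. Eur. Math. Soc. \textbf{17} (2015), 3015--3036.

\bibitem[BKV]{BKV} R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky, {\it On the depth $r$ Bernstein projector}. Selecta Math. \textbf{22} (2016), 2271--2311.

\bibitem[Cha]{Cha} K. Y. Chan, {\it Ext-multiplicity theorem for standard representations of $(GL_{n+1},GL_n)$}. Math. Z. \textbf{303} (2023).

\bibitem[Che]{Che} R. Chen, {\it Ext-vanishing result for Gan--Gross--Prasad model}. Preprint (2023).

\bibitem[CS]{CS} K. Y. Chan, G. Savin, {\it A vanishing Ext-branching theorem for $(GL_{n+1}(F),GL_n(F))$}. Duke Math. J. \textbf{170} (2021), 2237--2261.

\bibitem[Ge1]{Ge1} Y. Ge, {\it Multiplicity one for five strongly tempered spherical varieties}. arXiv:2610.17888.

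\bibitem[Ge2]{Ge2} Y. Ge, {\it Multiplicity one for a linear spherical pair and its unitary analogue}. arXiv:2611.02670.

\bibitem[GI]{GI} W. T. Gan, A. Ichino, {\it The Gross--Prasad conjecture and local theta correspondence}. Invent. Math. \textbf{206} (2016), 705--799.

\bibitem[GK]{GK} I. M. Gelfand, D. Kazhdan, {\it Representations of the group $GL(n,K)$ where $K$ is a local field}. In: Lie Groups and Their Representations, Halsted, New York, 1975, 95--118.

\bibitem[Hof]{Hof} A. J. Hoffman, {\it On approximate solutions of systems of linear inequalities}. J. Research Nat. Bur. Standards \textbf{49} (1952), 263--265.

\bibitem[Kon]{Kon} T. Konno, {\it A note on the Langlands classification and irreducibility of induced representations of $p$-adic groups}. Kyushu J. Math. \textbf{57} (2003), 383--409.

\bibitem[Lan]{Lan} E. Landvogt, {\it Some functorial properties of the Bruhat--Tits building}. J. Reine Angew. Math. \textbf{518} (2000), 213--241.

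\bibitem[Mez]{Mez} D. Mezer, {\it Multiplicity one theorems over positive characteristic}. Preprint (2020).

\bibitem[MN]{MN} K. McGerty, T. Nevins, {\it Compatibility of $t$-structures for quantum symplectic resolutions}. Duke Math. J. \textbf{165} (2016), 2529--2585.

\bibitem[MS]{MS} R. Meyer, M. Solleveld, {\it Resolutions for representations of reductive $p$-adic groups via their buildings}. J. Reine Angew. Math. \textbf{647} (2010), 115--150.

\bibitem[MW]{MW} C. M{\oe}glin, J.-L. Waldspurger, {\it La conjecture locale de Gross--Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral}. Ast\'erisque \textbf{347} (2012), 167--216.

\bibitem[Pra]{Pra} D. Prasad, {\it Ext-analogues of branching laws}. Proceedings of the ICM, Rio de Janeiro 2018, Vol. II.

\bibitem[SS]{SS} P. Schneider, U. Stuhler, {\it Representation theory and sheaves on the Bruhat--Tits building}. Publ. Math. IH\'ES \textbf{85} (1997), 97--191.

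\bibitem[SV]{SV} Y. Sakellaridis, A. Venkatesh, {\it Periods and harmonic analysis on spherical varieties}. Ast\'erisque \textbf{396} (2017).

\bibitem[vdD]{vdD} L. van den Dries, {\it Tame topology and o-minimal structures}. Cambridge University Press, 1998.

\bibitem[Wa03]{Wa03} J.-L. Waldspurger, {\it La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}. J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.

\bibitem[Wa12]{Wa12} J.-L. Waldspurger, {\it Une variante d'un r\'esultat de Aizenbud, Gourevitch, Rallis et Schiffmann}. Ast\'erisque \textbf{346} (2012), 313--318.

\end{thebibliography}
\end{document}
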